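\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Br}{\mathfrak{B}}

\title{Exact null controllability of coupled heat equations with impulse controls: a Brjuno-type criterion on the impulse instants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finitely many localized impulses cannot steer the heat equation exactly to zero, whereas controls acting on a time set of positive measure can. We determine all the time sets that can. The heat equation with a bounded potential is null controllable at the instants of a set $E$ if and only if $E$ contains an increasing sequence with $\sum_j2^{-j}\log\frac1{t_{j+1}-t_j}<+\infty$. If $\Br(E)$ is the infimum of these sums, then the logarithm of the control cost is comparable to $e^{\Br(E)}$, uniformly in $E$. If $\Br(E)=+\infty$, then no nonzero state can be steered to zero. The same criterion holds for fully actuated coupled heat equations. For $n$ coupled equations with one control acting along a rapidly convergent sequence, the criterion is Kalman's rank condition together with the same series, with $2^{-j/n}$ in place of $2^{-j}$. As applications, we find exactly which Hausdorff gauges guarantee null controllability, and we obtain the spectral condition for exact null controllability with bounded, periodic, localized impulse controls.
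\end{abstract}
\vskip 10pt
\noindent\textbf{Keywords.} Null controllability, Impulse control, Coupled heat equation, Brjuno condition, Constrained controllability
\vskip 10pt
\noindent\textbf{2020 Mathematics Subject Classifications.} 35K40, 93B05, 93B07, 93C20

\section{Introduction}

The following notation is fixed for the whole paper. The set $\Omega\subset\mathbb R^N$ is bounded, open and connected, and has a smooth boundary. The set $\omega\subset\Omega$ is open, nonempty and \emph{not dense} in $\Omega$, and $\chi_\omega$ is its characteristic function. We are given $T>0$, a real potential $a\in L^\infty(\Omega\times(0,T))$, and matrices $P\in\mathbb R^{n\times n}$ and $Q\in\mathbb R^{n\times m}$. The $L^2(\Omega)$ norm and inner product of scalar or vector-valued functions are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. We write $\lambda_1<\lambda_2$ for the first two Dirichlet eigenvalues of $-\triangle$, and $e_1$ for a normalized first eigenfunction. The evolution operator of the scalar equation
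\begin{equation}\label{free}
\partial_tf=\triangle f+af\ \mbox{ in }\Omega,\qquad f=0\ \mbox{ on }\partial\Omega,
\end{equation}
is $U(t,s)$; it acts on vector-valued functions component by component. Positive constants $C,c,\dots$ may depend on $\Omega,\omega,T,a,P,Q$, but never on the instants at which the control acts, unless we say so.

\subsection{Control problem}

Let $E\subset(0,T]$ be a nonempty Borel set. We study the system
\begin{equation}\label{sys}
\begin{cases}
\partial_ty=\triangle y+ay+Py,& t\neq t_j,\\
y(t_j)=y(t_j^-)+\chi_\omega Qu_j,& j\geq1,\\
y|_{\partial\Omega}=0,\quad y(0)=y_0\in(L^2(\Omega))^n,
\end{cases}
\end{equation}
where the instants $t_j$ must be taken in $E$ and $\sum_j\|u_j\|<+\infty$. To make the negative results stronger, we allow more controls than these. A \emph{control on $E$} is a Borel measure $u$ with values in $(L^2(\Omega))^m$, concentrated on $E$, whose total variation $|u|$ is finite. The corresponding solution is
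\begin{equation}\label{duh}
y(t)=e^{tP}U(t,0)y_0+\int_{[0,t]}e^{(t-s)P}U(t,s)\chi_\omega Q\,du(s).
\end{equation}
Sequences of impulses are the atomic measures. The usual distributed controls supported in $\omega\times E$ are the absolutely continuous ones. We say that $u$ \emph{steers $y_0$ to zero} if $y(T)=0$.

\begin{definition}
\begin{enumerate}
\item[(i)] The system \eqref{sys} is null controllable on $E$ if every $y_0$ is steered to zero by some control on $E$. The control cost is
\[
\mathcal N(E):=\sup_{\|y_0\|\leq1}\inf\{|u|:\ u\mbox{ is a control on $E$ steering $y_0$ to zero}\}\in[0,+\infty].
\]
\item[(ii)] The system is observable on $E$ if there is a finite $\mathcal C$ such that all the adjoint states $\varphi(t)=e^{(T-t)P^\top}U(T,t)^*\zeta$, $\zeta\in(L^2(\Omega))^n$, satisfy
\begin{equation}\label{obs}
\|\varphi(0)\|\leq\mathcal C\sup_{t\in E}\|\chi_\omega Q^\top\varphi(t)\|.
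\end{equation}
The best constant is denoted by $\mathcal C(E)$.
\end{enumerate}
\end{definition}

The question of this paper is: for which sets $E$ do these properties hold?

\subsection{Main results}

For a bounded set $E\subset\mathbb R$, define
\begin{equation}\label{brj}
\Br(E):=\inf\Big\{\sum_{j=1}^{\infty}2^{-j}\log\frac1{t_{j+1}-t_j}:\ t_1<t_2<\cdots,\ \ t_j\in E\Big\},
\end{equation}
with $\inf\emptyset=+\infty$. Note that $\Br(E)\geq-\log T$ when $E\subset[0,T]$.

Our first theorem answers the question completely when every equation is actuated. It contains the scalar heat equation as the case $n=m=1$, $Q=1$.

\begin{theorem}\label{thm1}
Let $\operatorname{rank}Q=n$. For each nonempty Borel set $E\subset(0,T]$, the following are equivalent:
\begin{enumerate}
\item[(i)] The system \eqref{sys} is null controllable on $E$.
\item[(ii)] At least one $y_0\neq0$ is steered to zero by a control on $E$.
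\item[(iii)] The system \eqref{sys} is observable on $E$.
\item[(iv)] $\Br(E)<+\infty$.
\end{enumerate}
When they hold, the null controls can be chosen as sequences of impulses, and
\begin{equation}\label{cost}
c\,e^{\Br(E)}\leq\log\big(2+\mathcal C(E)\big)\leq\log\big(2+\mathcal N(E)\big)\leq C\,e^{\Br(E)},
\end{equation}
with $c,C>0$ independent of $E$.
\end{theorem}

With fewer controls than equations, the Kalman condition
\begin{equation}\label{kal}
\operatorname{rank}(Q,PQ,\dots,P^{n-1}Q)=n
\end{equation}
comes in. When it holds, we let $\kappa$ be the least integer with $\operatorname{rank}(Q,PQ,\dots,P^{\kappa-1}Q)=n$. Our second theorem shows that $\kappa$ changes the base of the series.

\begin{theorem}\label{thm2}
\begin{enumerate}
\item[(i)] If \eqref{sys} is null controllable on $E$, then \eqref{kal} holds and $\Br(E)<+\infty$.
\item[(ii)] If \eqref{kal} holds and $E$ contains a sequence $t_1<t_2<\cdots$ with
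\begin{equation}\label{brk}
\sum_{j=1}^\infty2^{-j/\kappa}\log\frac1{t_{j+1}-t_j}<+\infty,
\end{equation}
then \eqref{sys} is null controllable by impulses at the instants $t_j$.
\item[(iii)] Assume \eqref{kal} and $n=m\kappa$; the latter is automatic when $m=1$. Let $E=\{t_j\}_{j\geq1}$, where $t_j$ increases to $t_*$ and $(t_*-t_{j+1})/(t_*-t_j)\to0$. Then \eqref{sys} is null controllable on $E$ if and only if \eqref{brk} holds. If \eqref{brk} fails, no $y_0\neq0$ can be steered to zero.
\end{enumerate}
\end{theorem}

Next we measure the size of $E$. A \emph{gauge} is a continuous increasing function $h$ on $[0,+\infty)$ such that $h(0)=0$ and $h(r)/r$ is nonincreasing. The $h$-content of $E$ is the infimum of $\sum_ih(|I_i|)$ over all countable coverings of $E$ by intervals $I_i$.

\begin{corollary}\label{cor}
Assume \eqref{kal}, and let $h$ be a gauge. The system \eqref{sys} is null controllable on every Borel set $E\subset(0,T]$ of positive $h$-content if and only if
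\begin{equation}\label{gauge}
\int_0^{1/2}\frac{h(r)}{r\log(1/r)}\,dr<+\infty.
\end{equation}
\end{corollary}

Finally, let $a=0$ and repeat $E$ with period $T$. We say that \eqref{sys} is \emph{constrained null controllable} if every $y_0$ can be brought to zero at some time $kT$, $k\in\mathbb N$, by a control on $E+T\mathbb N$ whose total variation on each period $(lT,(l+1)T]$ is at most $1$.

\begin{theorem}\label{thm3}
Let $a=0$.
\begin{enumerate}
\item[(i)] Suppose that \eqref{sys} is null controllable on $E$. Then it is constrained null controllable if and only if
\begin{equation}\label{spec}
\sigma(P)\subset\{\rho\in\mathbb C:\operatorname{Re}\rho\leq\lambda_1\}.
\end{equation}
\item[(ii)] Suppose that $\operatorname{rank}Q=n$. Then \eqref{sys} is constrained null controllable if and only if $\Br(E)<+\infty$ and \eqref{spec} holds.
\end{enumerate}
\end{theorem}

\subsection{Some comments}

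\begin{itemize}
\item \emph{Earlier work on time sets.} Null controllability of the heat equation on a time interval is due to Lebeau and Robbiano \cite{LR} and to Fursikov and Imanuvilov \cite{FI}. It was extended to time sets of positive measure by G.~Wang \cite{W}, and to such sets in the presence of potentials in \cite{PW,PWZ}. Burq and Moyano \cite{BM} obtained null controls made of impulses along an increasing sequence whose gaps decrease at most geometrically; see also \cite{PWX} for the use of infinitely many impulses in stabilization. In the negative direction, Qin and G.~Wang \cite{QW} proved that finitely many localized impulses do not give null controllability. As far as we know, no condition on $E$ that is both necessary and sufficient was available, even for $\partial_ty=\triangle y$ on an interval.

\item \emph{Earlier work on coupled systems.} Kalman-type criteria for distributed controls are given in \cite{ABDG,LZ}, and for measurable control sets in \cite{CL}. With finitely many impulses, rank conditions give approximate controllability \cite{QW}. The starting point of this paper is the work of L.~Wang, Yan and Yu \cite{WYY} on bounded periodic impulses. They proved that, under a rank condition, \eqref{spec} characterizes constrained exact null controllability when $\omega=\Omega$. For localized controls they obtained approximate null controllability under a condition stronger than \eqref{spec}. Theorem~\ref{thm3} gives the exact result for localized controls. Their question on the approximate problem is answered in Remark~\ref{rem}.

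\item \emph{Examples.} Suppose $t_*-t_j=\exp(-2^j/j^p)$ for large $j$. The heat equation is null controllable on $\{t_j\}$ if and only if $p>1$. Suppose instead $t_*-t_j=\exp(-\beta^j)$ with $\beta>1$. Then $n$ equations with one control, under \eqref{kal}, are null controllable if and only if $\beta^n<2$. The direction of time matters: no state other than zero can be steered to zero along a decreasing sequence, however slowly it converges. Condition \eqref{gauge} holds for $h(r)=(\log\log(1/r))^{-p}$ (near $r=0$) exactly when $p>1$. In particular, every time set of positive Hausdorff dimension is sufficient.

\item \emph{The cost.} For an interval $E$ of length $\tau$, the infimum in \eqref{brj} corresponds to the gaps $2^{-j}\tau$, so that $e^{\Br(E)}=4/\tau$. Thus \eqref{cost} extends the classical cost $e^{C/\tau}$ of fast controls, and its optimality \cite{FZ,M}, to arbitrary time sets. The series in \eqref{brj} has the form of Brjuno's small divisor condition, and \eqref{cost} resembles the estimate of the size of Siegel disks by the Brjuno sum \cite{Y}. We use this only as an analogy.

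\item \emph{The method.} The positive results follow the Lebeau--Robbiano alternation of control and dissipation. They rest on the interpolation inequality at one time of \cite{PW,PWZ} and on the cost of one impulse, which for time-independent equations goes back to \cite{PWX}. Gaussian bounds were used to bound the cost from below on intervals in \cite{FZ,M}. The main new ingredient is Proposition~\ref{low}. There we split $E$ into clusters, whose lengths obey the same quadratic recursion as the optimal controls, and we propagate smallness backward in time from cluster to cluster.

\item \emph{What is not proved.} When $\kappa\geq2$ and $E$ is arbitrary, there is a gap between (i) and (ii) in Theorem~\ref{thm2}. We close it only in the situation of (iii) and in the sense of Corollary~\ref{cor}. Also, $\omega$ cannot be arbitrary: if $\omega=\Omega$ and $\operatorname{rank}Q=n$, one impulse is enough.
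\end{itemize}

\subsection{Plan of this paper}

Section 2 collects three lemmas. Theorem~\ref{thm1} is proved in Section 3, Theorem~\ref{thm2} in Section 4, Corollary~\ref{cor} in Section 5 and Theorem~\ref{thm3} in Section 6. Two classical estimates are proved in the appendix.

\section{Preliminaries}

Replacing $(a,P)$ by $(a-\|a\|_\infty,P+\|a\|_\infty I_n)$ changes neither the system nor \eqref{kal} nor $\kappa$. We may therefore assume that $a\leq0$. We extend $a$ by zero for $t>T$. Then each $U(t,s)$ is a contraction. Put
\[
b(s):=e^{-sP}Q,\qquad \bar b:=1+\max_{0\leq s\leq T}\|b(s)\|,\qquad w(t):=e^{-tP}y(t).
\]
By \eqref{duh},
\begin{equation}\label{w}
w(t)=U(t,0)y_0+\int_{[0,t]}U(t,s)\chi_\omega b(s)\,du(s),
\end{equation}
and $u$ steers $y_0$ to zero exactly when $w(T)=0$. Constant matrices commute with $U(t,s)$.

Since $\omega$ is not dense, we can fix an open ball $\omega'\subset\Omega$ at positive distance from $\omega$. A \emph{free solution} on $[s,t]$ is a scalar or vector-valued function $f$ with $f(\cdot)=U(\cdot,s)f(s)$.

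\begin{lemma}\label{basic}
There are $\theta\in(0,1)$, $C_*\geq1$ and $c_*>0$, depending on $a$ only through $\|a\|_\infty$, with the following properties. Let $0\leq s<t\leq T+4$, and let $f$ be a free solution on $[s,t]$. Then
\begin{gather}
\|f(t)\|\leq e^{C_*/(t-s)}\|\chi_Gf(t)\|^\theta\|f(s)\|^{1-\theta}\quad\mbox{for }G=\omega\mbox{ and }G=\omega',\label{int}\\
\|f(s+\alpha(t-s))\|\leq C_*\|f(s)\|^{1-\alpha}\|f(t)\|^\alpha\quad\mbox{for }0\leq\alpha\leq1.\label{cvx}
\end{gather}
Moreover,
\begin{equation}\label{gau}
\|\chi_{\omega'}U(t,s)\chi_\omega v\|\leq e^{-c_*/(t-s)}\|v\|\quad\mbox{for all }v\in L^2(\Omega).
\end{equation}
\end{lemma}

For scalar solutions, \eqref{int} is the interpolation inequality at one time of \cite{PWZ}; see also \cite{PW,P}. The vector-valued case follows by summing over the components and using H\"older's inequality. The estimates \eqref{cvx} and \eqref{gau} are classical, and we prove them in the appendix. It follows from \eqref{int} and \eqref{cvx} that
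\begin{equation}\label{uc}
\mbox{a free solution on $[s,t]$ with $\chi_{\omega'}f(t)=0$ vanishes on $[s,t]$.}
\end{equation}

The next lemma gives the cost of one impulse.

\begin{lemma}\label{one}
Let $0\leq s<t\leq T$, $g:=t-s$ and $B>0$. For each scalar or vector-valued $f$ in $L^2(\Omega)$, there is a $v$ such that
\[
\|U(t,s)(f+\chi_\omega v)\|\leq e^{-B}\|f\|\quad\mbox{and}\quad\|v\|\leq e^{C(1/g+\sqrt{B/g})}\|f\|.
\]
\end{lemma}

\begin{proof}
Let $\|\zeta\|=1$ and $\psi(r):=U(t,t-r)^*\zeta$ for $0\leq r\leq g$. This is a free solution for the time-reversed potential, so Lemma~\ref{basic} applies to it. Suppose that $\|\psi(g)\|>e^{-B}$, and put $\ell:=\min\{g,\sqrt{g/B}\}$. By \eqref{cvx},
\[
\|\psi(g-\ell)\|\leq C_*\|\psi(g)\|^{1-\ell/g}\leq C_*e^{B\ell/g}\|\psi(g)\|.
\]
We insert this into \eqref{int} on $[g-\ell,g]$. Since $1/\ell\leq1/g+\sqrt{B/g}$ and $B\ell/g\leq\sqrt{B/g}$, we obtain $\|\psi(g)\|\leq\Lambda\|\chi_\omega\psi(g)\|$ with $\Lambda:=e^{C(1/g+\sqrt{B/g})}$. Hence, for every $\zeta$,
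\[
\|U(t,s)^*\zeta\|\leq\Lambda\|\chi_\omega U(t,s)^*\zeta\|+e^{-B}\|\zeta\|.
\]
The right-hand side is the support function of the closed convex set
\[
\{U(t,s)\chi_\omega v+z:\ \|v\|\leq\Lambda,\ \|z\|\leq e^{-B}\}.
\]
By the separation theorem, this set contains $-U(t,s)f$ whenever $\|f\|\leq1$.
\end{proof}

\begin{lemma}\label{rank}
Assume \eqref{kal}. There is an $h_0>0$ with the following property. Let $t_1<\dots<t_\kappa$ be points of $[0,T]$ with $t_\kappa-t_1\leq h_0$, whose gaps are at least $\gamma\in(0,T]$. Then there are $L_1,\dots,L_\kappa\in\mathbb R^{m\times n}$ such that
\[
\sum_{j=1}^\kappa b(t_j)L_j=I_n\quad\mbox{and}\quad\|L_j\|\leq C\gamma^{1-\kappa}.
\]
If $n=m\kappa$, then also $L_jb(t_j)=I_m$, and $L_jb(t_i)=0$ for $i\neq j$.
\end{lemma}

\begin{proof}
Let $v\in\mathbb R^n$ be a unit vector and $\phi(t):=b(t)^\top v$. By the definition of $\kappa$, $\max_{k<\kappa}|\phi^{(k)}(t_1)|\geq c$. The divided difference of $\phi$ at $t_1,\dots,t_{k+1}$ equals $\phi^{(k)}(t_1)/k!+O(h_0)$, and its norm is at most $C\gamma^{-k}\max_j|\phi(t_j)|$. For small $h_0$ this gives $\max_j|b(t_j)^\top v|\geq c\gamma^{\kappa-1}$. So the matrix $(b(t_1),\dots,b(t_\kappa))$ has a right inverse of norm at most $C\gamma^{1-\kappa}$, and we take its blocks as the $L_j$. If $n=m\kappa$, the matrix is square, and its right inverse is also a left inverse.
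\end{proof}

Given an increasing sequence in $\overline E$, we can move each term into $E$ so that each gap changes by a factor as close to $1$ as we wish. Consequently,
\begin{equation}\label{clo}
\Br(\overline E)=\Br(E).
\end{equation}

\section{Proof of Theorem~\ref{thm1}}

The two propositions below are stated for general $Q$, because they are used again in Section 4.

\subsection{Construction of the controls}

Given $t_1<t_2<\cdots$ in $(0,T]$, we group the indices into the \emph{rounds}
\[
R_r:=\{j:\ (r-1)\kappa<j\leq r\kappa\},\qquad r\geq1.
\]

\begin{proposition}\label{up}
Assume \eqref{kal}. If $\kappa\geq2$, assume also that all the $t_j$ lie in an interval of length $h_0$. Put $\gamma_r:=\min_{j\in R_r}(t_{j+1}-t_j)$, and suppose that
\[
S:=\sum_{r\geq1}2^{-r}\log(1/\gamma_r)<+\infty.
\]
Then each $y_0$ is steered to zero by impulses $u_j$ at the instants $t_j$ with $\sum_j\|u_j\|\leq2\exp(Ce^S)\|y_0\|$.
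\end{proposition}

\begin{proof}
Let $s_r:=t_{(r-1)\kappa+1}$ be the first instant of round $r$.

\vskip 5pt
\emph{Step 1. There is a $C_0$ such that, for each $B>0$, the impulses of round $r$ can be chosen so that}
\begin{equation}\label{round}
\|w(s_{r+1}^-)\|\leq e^{-B}\|w(s_r^-)\|,\qquad\sum_{j\in R_r}\|u_j\|\leq e^{C_0(1/\gamma_r+\sqrt{B/\gamma_r})}\|w(s_r^-)\|.
\end{equation}

Take the matrices $L_j$, $j\in R_r$, from Lemma~\ref{rank}, and put $f_j:=U(t_j,s_r)L_jw(s_r^-)$. Then $\|f_j\|\leq e^{C/\gamma_r}\|w(s_r^-)\|$ and
\[
w(s_{r+1}^-)=\sum_{j\in R_r}b(t_j)\,U(s_{r+1},t_j)(f_j+\chi_\omega u_j).
\]
Each interval $[t_j,s_{r+1}]$ has length at least $\gamma_r$. We choose $u_j$ by Lemma~\ref{one}, with $B+C'/\gamma_r$ in place of $B$ and $C'$ large. This gives \eqref{round}.

\vskip 5pt
\emph{Step 2. We choose $B$ in each round.}

Define
\[
\alpha_r:=\exp\Big(\sum_{i\geq r}2^{r-i-1}\log\frac1{\gamma_i}\Big).
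\]
Then $\alpha_1=e^S$ and $\alpha_r^2=\alpha_{r+1}/\gamma_r$. The weights in the sum add up to $1$, and $\gamma_i\to0$. Hence $\alpha_r\geq1/T$ and $\alpha_r\to+\infty$. Fix $M$ such that $C_0(1+\sqrt M)\leq M$ and $e^{-M/T}\leq1/2$.

Call round $r$ \emph{active} if $\alpha_{r+1}>\alpha_r$. In an active round we use Step 1 with $B=M\alpha_{r+1}$. In the other rounds we apply no impulse. Let $k(r)$ be the number of active rounds before round $r$. We show by induction that
\begin{equation}\label{ind}
\|w(s_r^-)\|\leq2^{-k(r)}e^{M(\alpha_1-\alpha_r)}\|y_0\|.
\end{equation}
This holds for $r=1$. It passes from $r$ to $r+1$ in an inactive round, because $U$ is a contraction. In an active round, the first inequality in \eqref{round} gives the factor $e^{-M\alpha_{r+1}}$, and $e^{-M\alpha_r}\leq1/2$. So \eqref{ind} holds for all $r$.

In an active round, $1/\gamma_r=\alpha_r^2/\alpha_{r+1}<\alpha_r$ and $\sqrt{B/\gamma_r}=\sqrt M\alpha_r$. By \eqref{round} and \eqref{ind},
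\[
\sum_{j\in R_r}\|u_j\|\leq e^{M\alpha_r}\|w(s_r^-)\|\leq2^{-k(r)}e^{M\alpha_1}\|y_0\|.
\]
Summing over the active rounds gives $\sum_j\|u_j\|\leq2e^{M\alpha_1}\|y_0\|$. Finally,
\[
\|w(T)\|\leq\|w(s_r^-)\|+\bar b\sum_{j>(r-1)\kappa}\|u_j\|\to0\quad\mbox{as }r\to\infty.\qedhere
\]
\end{proof}

\subsection{The obstruction}

Put $c_1:=c_*/4$, and fix $\eta\in(0,1/4]$ so small that
\begin{equation}\label{eta}
C_*\eta\leq\frac{\theta c_1}2\quad\mbox{and}\quad\frac{\theta c_1}{2\eta}\geq c_1+\log(2C_*).
\end{equation}

\begin{proposition}\label{low}
Let $0\leq p<T$, and let $F\subset[p,T]$ be compact and nonempty. Suppose that $f\in(L^2(\Omega))^n$ and a control $u$ on $F$ satisfy
\[
U(T,p)f+\int_FU(T,s)\chi_\omega b(s)\,du(s)=0.
\]
Put $K:=\|f\|+\bar b|u|$. Then, for each $\delta\in(0,1]$ with $\eta\delta>e^{-\Br(F)}$,
\begin{equation}\label{lowest}
\|\chi_{\omega'}U(\min F+4\delta,p)f\|\leq2Ke^{-c_1/\delta}.
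\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. We cover $F$ by finitely many clusters.}

Put $s_1:=\min F$ and $\delta_1:=\delta$. Suppose that $s_j$ and $\delta_j$ have been defined. If $F$ has no point $\geq s_j+\delta_j$, we stop and put $J:=j$. Otherwise, $s_{j+1}$ is the smallest such point, and
\begin{equation}\label{rec}
g_j:=s_{j+1}-s_j\geq\delta_j,\qquad\delta_{j+1}:=\frac{\eta\,\delta_j^2}{g_j}\leq\eta\delta_j.
\end{equation}
Take logarithms in the definition of $\delta_{j+1}$, divide by $2^j$ and sum over $j\leq k$. This gives
\[
\sum_{j=1}^k2^{-j}\log\frac1{g_j}=\log\frac1\delta+(1-2^{-k})\log\frac1\eta-2^{-k}\log\frac1{\delta_{k+1}}\leq\log\frac1{\eta\delta}.
\]
If the process never stopped, the sequence $(s_j)$ would give $\Br(F)\leq\log(1/(\eta\delta))$, against the hypothesis. So it stops, and the disjoint intervals $I_j:=[s_j,s_j+\delta_j)$, $1\leq j\leq J$, cover $F$.

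For $1\leq j\leq J+1$, let $Y_j$ be the state produced by the first $j-1$ clusters:
\[
Y_j(t):=U(t,p)f+\int_{I_1\cup\dots\cup I_{j-1}}U(t,s)\chi_\omega b(s)\,du(s).
\]
For $j\geq2$ it is a free solution for $t\geq s_{j-1}+\delta_{j-1}$, and $Y_1$ is a free solution for $t\geq p$. In all cases $\|Y_j(t)\|\leq K$. The function $Y_{J+1}$ is in fact a free solution for $t\geq\max F$, and $Y_{J+1}(T)=0$. By \eqref{uc},
\begin{equation}\label{end}
Y_{J+1}(t)=0\quad\mbox{for }t\geq\max F.
\end{equation}

Put $\tau_j:=s_j+4\delta_j$. We shall prove by downward induction on $j\leq J$ that
\begin{equation}\tag{$H_j$}
\|\chi_{\omega'}Y_j(\tau_j)\|\leq2Ke^{-c_1/\delta_j}.
\end{equation}
The statement $(H_1)$ is \eqref{lowest}. Call an index $i\leq J$ \emph{wide} if $i=J$ or $g_i\geq2\delta_i$.

\vskip 5pt
\emph{Step 2. Let $i$ be wide, and assume $(H_{i+1})$ if $i<J$. Then}
\begin{equation}\label{wide}
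\|Y_{i+1}(s_i+2\delta_i)\|\leq Ke^{-c_1/\delta_i}.
\end{equation}

For $i=J$ this follows from \eqref{end}. Let $i<J$. The function $Y_{i+1}$ is a free solution on $[s_i+\delta_i,\tau_{i+1}]$. This interval has length $\ell=g_i-\delta_i+4\delta_{i+1}$, and $\delta_i\leq\ell\leq g_i$ because $i$ is wide and $\eta\leq1/4$. By \eqref{int} with $G=\omega'$, $(H_{i+1})$, \eqref{rec} and \eqref{eta},
\[
\|Y_{i+1}(\tau_{i+1})\|\leq2K\exp\Big(\frac{C_*}{\delta_i}-\frac{\theta c_1}{\delta_{i+1}}\Big)\leq2K\exp\Big(-\frac{\theta c_1}{2\delta_{i+1}}\Big).
\]
Now apply \eqref{cvx} on the same interval, with $\alpha=\delta_i/\ell\geq\delta_i/g_i$. We get
\[
\|Y_{i+1}(s_i+2\delta_i)\|\leq2C_*K\exp\Big(-\frac{\theta c_1\delta_i}{2g_i\delta_{i+1}}\Big)=2C_*K\exp\Big(-\frac{\theta c_1}{2\eta\delta_i}\Big).
\]
Since $\delta_i\leq1$, the second condition in \eqref{eta} gives \eqref{wide}.

\vskip 5pt
\emph{Step 3. We prove $(H_j)$, assuming $(H_k)$ for $j<k\leq J$.}

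Let $i\geq j$ be the first wide index. We have $g_k<2\delta_k$ for $j\leq k<i$, and $\delta_{k+1}\leq\delta_k/4$. Therefore
\[
s_i+2\delta_i\leq s_j+2\sum_{k=j}^i\delta_k\leq\tau_j.
\]
Since $U$ is a contraction and $\delta_i\leq\delta_j$, Step 2 gives $\|Y_{i+1}(\tau_j)\|\leq Ke^{-c_1/\delta_j}$.

The difference $Y_{i+1}-Y_j$ is produced by the part of $u$ carried by $I_j\cup\dots\cup I_i$. This set is contained in $[s_j,\tau_j)$, an interval of length $4\delta_j$. By \eqref{gau},
\[
\|\chi_{\omega'}(Y_{i+1}-Y_j)(\tau_j)\|\leq Ke^{-c_*/(4\delta_j)}=Ke^{-c_1/\delta_j}.
\]
Adding the two estimates proves $(H_j)$.
\end{proof}

\begin{corollary}\label{none}
Let $P$ and $Q$ be arbitrary. If $\Br(E)=+\infty$, then no $y_0\neq0$ is steered to zero by a control on $E$.
\end{corollary}

\begin{proof}
Let $u$ be a control on $E$ that steers $y_0$ to zero. By \eqref{clo}, $\Br(\overline E)=+\infty$, so $\overline E$ contains no interval. Hence there are arbitrarily small $p\in(0,T)$ outside $\overline E$. For such a $p$, put $F:=(\overline E\cap[p,T])\cup\{T\}$. Then $\min F>p$ and $\Br(F)=+\infty$.

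We apply Proposition~\ref{low} with $f=w(p)$ and let $\delta\to0$. This gives $\chi_{\omega'}U(\min F,p)w(p)=0$, and so $w(p)=0$ by \eqref{uc}. As $p\to0$, we have $w(p)\to y_0$ by \eqref{w}, because $u$ has no mass at $0$. Thus $y_0=0$.
\end{proof}

\subsection{End of the proof}

Here $\kappa=1$. Proposition~\ref{up} shows that (iv) implies (i), with controls that are sequences of impulses. Taking $S\leq\Br(E)+1$ and using $e^{\Br(E)}\geq1/T$, it also gives the last inequality in \eqref{cost}. Clearly (i) implies (ii), and (ii) implies (iv) by Corollary~\ref{none}.

By \eqref{duh},
\begin{equation}\label{dual}
\langle y(T),\zeta\rangle=\langle y_0,\varphi(0)\rangle+\int\langle\chi_\omega Q^\top\varphi(s),du(s)\rangle.
\end{equation}
Hence $\mathcal C(E)\leq\mathcal N(E)$. This is the middle inequality in \eqref{cost}, and it shows that (iv) implies (iii).

It remains to assume (iii) and to prove (iv) and the first inequality in \eqref{cost}. Fix $y_0$, independently of $E$, with $\|y_0\|=1$ and $\chi_{\omega'}y_0\neq0$. By \eqref{uc} and continuity,
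\[
\nu:=\min_{0\leq t\leq T+4}\|\chi_{\omega'}U(t,0)y_0\|>0.
\]
Put $F:=\overline E$. By \eqref{obs}, the map $\chi_\omega Q^\top\varphi|_F\mapsto-\langle y_0,\varphi(0)\rangle$ is a linear functional of norm at most $\mathcal C(E)$ on a subspace of $C(F;(L^2(\Omega))^m)$. By the Hahn--Banach and Riesz representation theorems, it is given by a measure $u$ on $F$ with $|u|\leq\mathcal C(E)$. By \eqref{dual}, $u$ steers $y_0$ to zero. Proposition~\ref{low} with $p=0$, together with \eqref{clo}, now yields
\[
\nu\leq2\bar b\,(1+\mathcal C(E))\,e^{-c_1/\delta}\quad\mbox{whenever }\eta^{-1}e^{-\Br(E)}<\delta\leq1.
\]
So $\Br(E)<+\infty$. If $e^{\Br(E)}\geq2/\eta$, the choice $\delta=2\eta^{-1}e^{-\Br(E)}$ gives $e^{\Br(E)}\leq C\log(2+\mathcal C(E))$. If $e^{\Br(E)}<2/\eta$, the same inequality is trivial. This completes the proof of Theorem~\ref{thm1}.\qed

\section{Proof of Theorem~\ref{thm2}}

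\subsection{Proof of (i) and (ii)}

If \eqref{kal} fails, there is a $v\in\mathbb R^n\setminus\{0\}$ with $v^\top b(s)=0$ for all $s$. Then $v^\top w$ is a free solution whatever the control. By \eqref{uc}, it does not vanish at $T$ unless $v^\top y_0=0$. Together with Corollary~\ref{none}, this proves (i).

For (ii), we discard finitely many $t_j$, so that the others lie in an interval of length $\min\{h_0,1\}$. Then $\log(1/\gamma_r)\leq\sum_{j\in R_r}\log(1/(t_{j+1}-t_j))$, and $2^{-r}\leq2^{-j/\kappa}$ for $j\in R_r$. So \eqref{brk} gives $S<+\infty$, and Proposition~\ref{up} applies.

\subsection{Proof of (iii)}

In view of (ii), it suffices to assume that \eqref{brk} fails and that $y_0$ is steered to zero by impulses $u_j$ at the instants $t_j$, and to prove that $y_0=0$. We may assume $\|y_0\|+\bar b\sum_j\|u_j\|\leq1$. For $r\geq2$, put
\[
D_r:=t_*-t_{(r-1)\kappa+1},\qquad p_r:=t_{(r-1)\kappa},\qquad G_r:=t_{(r-1)\kappa+1}-p_r.
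\]
The assumption on the sequence gives $D_{r+1}/D_r\to0$ and $D_r/G_r\to0$. It also shows that, for large $r$, the gaps inside round $r$ are at least $D_{r+1}$, and that the failure of \eqref{brk} implies
\begin{equation}\label{div}
\sum_r2^{-r}\log(1/D_r)=+\infty.
\end{equation}
Let
\[
Y_r(t):=U(t,0)y_0+\sum_{j\leq(r-1)\kappa}U(t,t_j)\chi_\omega b(t_j)u_j.
\]
This is a free solution for $t\geq p_r$, of norm at most $1$. Define $A_r\in[0,+\infty]$ by
\[
\|Y_r(t_*+D_r)\|=e^{-A_r}.
\]
In the next two steps, $r$ is larger than a number that depends on the sequence $(t_j)$.

\vskip 5pt
\emph{Step 1. There is a $c_2>0$ such that $A_r\geq c_2/D_r$.}

By \eqref{uc}, $w(t)=0$ for $t\geq t_*$. So $-Y_r(t_*+D_r)$ is the contribution of the impulses in $[t_*-D_r,t_*)$. By \eqref{gau}, its norm on $\omega'$ is at most $e^{-c_*/(2D_r)}$. Applying \eqref{int} on $[p_r,t_*+D_r]$, we obtain $A_r\geq\theta c_*/(2D_r)-C_*/G_r$. The claim follows, since $D_r/G_r\to0$.

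\vskip 5pt
\emph{Step 2. There is a $c_3\in(0,1]$ such that $A_r\geq c_3\sqrt{A_{r+1}/D_r}$.}

Let $A$ be any finite number with $c_2/D_{r+1}\leq A\leq A_{r+1}$, and put $\delta:=\sqrt{D_r/A}$. Then
\begin{equation}\label{del}
\delta\leq\sqrt{D_rD_{r+1}/c_2}\leq D_r.
\end{equation}
Lemma~\ref{rank} gives matrices $L_j$, $j\in R_r$, of norm at most $\Lambda:=CD_{r+1}^{1-\kappa}$, where we may take $\Lambda\geq1$. For $j\in R_r$, consider
\[
f_j(t):=L_jY_r(t)+U(t,t_j)\chi_\omega u_j,\qquad t\geq t_j.
\]
This is a free solution of norm at most $2\Lambda$. Since $n=m\kappa$, the matrix $L_j$ annihilates the other impulses of round $r$, so that $f_j(t)=L_jY_{r+1}(t)$ for $t\geq t_*$. In particular, $\|f_j(t_*+D_r)\|\leq\Lambda e^{-A}$.

The interval $[t_j,t_*+D_r]$ has length between $D_r$ and $2D_r$. Hence, by \eqref{cvx},
\[
\|f_j(t_j+\delta)\|\leq C\Lambda e^{-A\delta/(2D_r)}=C\Lambda e^{-1/(2\delta)}.
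\]
Combined with \eqref{gau}, this gives $\|\chi_{\omega'}L_jY_r(t_j+\delta)\|\leq C\Lambda e^{-c/\delta}$. We now apply \eqref{int} to the free solution $L_jY_r$ on $[p_r,t_j+\delta]$, and then use that $U$ is a contraction:
\[
\|L_jY_r(t_*+D_r)\|\leq\|L_jY_r(t_j+\delta)\|\leq C\Lambda\,e^{C_*/G_r-\theta c/\delta}.
\]
Since $Y_r=\sum_{j\in R_r}b(t_j)L_jY_r$, it follows that
\[
A_r\geq\frac{\theta c}\delta-\frac{C_*}{G_r}-\log(C\Lambda).
\]
By \eqref{del}, $\delta/G_r$ and $\delta\log(C\Lambda)$ tend to $0$ as $r\to\infty$, uniformly in $A$. So $A_r\geq c_3/\delta=c_3\sqrt{A/D_r}$. Letting $A\to A_{r+1}$ proves the claim.

\vskip 5pt
\emph{Step 3. We conclude.}

Fix $r_0$ so large that Steps 1 and 2 apply, and that $A_r\geq1$, for all $r\geq r_0$. Iterating Step 2 gives
\[
\log A_{r_0}\geq2\log c_3+\sum_{r=r_0}^R2^{r_0-r-1}\log\frac1{D_r}\quad\mbox{for every }R\geq r_0.
\]
By \eqref{div}, $A_{r_0}=+\infty$. Then \eqref{uc} gives $Y_{r_0}(T)=0$. This means that finitely many impulses steer $y_0$ to zero. A finite set has $\Br=+\infty$, so $y_0=0$ by Corollary~\ref{none}.\qed

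\section{Proof of Corollary~\ref{cor}}

For any $\beta>1$, the substitution $r=\exp(-\beta^x)$ shows that \eqref{gauge} is equivalent to $\sum_jh(\exp(-\beta^j))<+\infty$.

\vskip 5pt
\emph{Step 1. Condition \eqref{gauge} is sufficient.}

Let $E$ have positive $h$-content. Fix $\beta\in(1,2^{1/\kappa})$, and put $\delta_j:=\exp(-\beta^{j+j_0})$. We take $j_0$ so large that $\sum_jh(\delta_j)$ is smaller than the content of $E$. Let $s_1:=\min\overline E$, and let $s_{j+1}$ be the smallest point of $\overline E$ that is $\geq s_j+\delta_j$. This process cannot stop, for otherwise the intervals $[s_j,s_j+\delta_j]$ would cover $E$. Choose $t_j\in E$ with $|t_j-s_j|<\delta_j/4$. Then $t_{j+1}-t_j\geq\delta_j/2$, so \eqref{brk} holds, and Theorem~\ref{thm2}(ii) applies.

\vskip 5pt
\emph{Step 2. If \eqref{gauge} fails, we construct a compact set $E$.}

Put $\ell_j:=\exp(-2^j)$. Then $\sum_jh(\ell_j)=+\infty$, and consequently $h(r)/r\to+\infty$ as $r\to0$. We define generations of finitely many disjoint closed intervals $I$, each with a mass $0<\mu(I)\leq h(|I|)$. Generation $0$ is $[T/2,T]$, with mass $h(T/2)$.

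Given generation $k-1$, choose $j_k\geq k$ such that
\[
h(\ell_j)\leq\mu(I)\quad\mbox{and}\quad4\ell_j\leq h(\ell_j)\,|I|/\mu(I)
\]
for all $j>j_k$ and all $I$ in that generation. Go through these intervals from left to right, and allot to them successive blocks of the indices $j_k+1,j_k+2,\dots$. We choose the block of $I$ so that the sum of the $h(\ell_j)$ over it lies in $[\mu(I),2\mu(I)]$.

Share the mass $\mu(I)$ among the indices of its block in proportion to $h(\ell_j)$. The shares $\mu_j$ decrease with $j$ and lie in $[h(\ell_j)/2,h(\ell_j)]$. Cut $I$ into consecutive cells of lengths $\mu_j|I|/\mu(I)\geq2\ell_j$. At the left end of each cell, place a closed interval of length $\ell_j$ and give it the mass $\mu_j$. These intervals form generation $k$. Let $E$ be the intersection of the generations. The masses define a nonzero measure $\mu$ on $E$.

\vskip 5pt
\emph{Step 3. The set $E$ has positive $h$-content, and $\Br(E)=+\infty$.}

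Let $X$ be an interval with $\mu(X)>0$. Consider the first generation in which $X$ meets at least two intervals. They have the same parent $I$, and consecutive indices $j,\dots,j'$. The interval $X':=X\cap I$ contains at least half of each of the cells $j,\dots,j'-1$. Hence
\[
\mu(X)\leq2\sum_{i=j}^{j'-1}\mu_i\leq4|X'|\frac{\mu(I)}{|I|}\leq4|X'|\frac{h(|I|)}{|I|}\leq4h(|X|).
\]
So the $h$-content of $E$ is at least $\mu(E)/4>0$.

Suppose that an increasing sequence $(t_i)$ in $E$ has a finite sum in \eqref{brj}. Then $t_{i+1}-t_i\geq\exp(-M2^i)$ for some $M$ and all $i$. Choose $k$ with $2^{j_k}>M$. Counted from the left, the $i$-th interval of generation $k$ has length $\exp(-2^{j_k+i})<t_{i+1}-t_i$, and the later ones are shorter. By induction, $t_i$ lies in the $i$-th interval or in a later one, for every $i$. This is impossible, since the generation is finite. Thus $\Br(E)=+\infty$, and by Theorem~\ref{thm2}(i) the system is not null controllable on $E$.\qed

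\section{Proof of Theorem~\ref{thm3}}

\emph{Step 1. Condition \eqref{spec} is necessary.}

We argue as in \cite{WYY}. Let $P^\top v=\rho v$ with $v\in\mathbb C^n\setminus\{0\}$ and $\epsilon:=\operatorname{Re}\rho-\lambda_1>0$. Put $z(t):=\int_\Omega v^\top y(t)\,e_1\,dx$. For a control satisfying the constraint, \eqref{duh} gives
\[
\big|e^{-(\rho-\lambda_1)t}z(t)-z(0)\big|\leq C\sum_{l\geq0}e^{-\epsilon lT}\quad\mbox{for all }t>0.
\]
So an initial state with $|z(0)|$ large cannot be brought to zero.

\vskip 5pt
\emph{Step 2. Condition \eqref{spec} is sufficient in (i).}

The controls on $E$ form a Banach space. By the closed graph theorem, null controllability on $E$ implies $\mathcal N(E)<+\infty$. Put $r_0:=1/(1+\mathcal N(E))$ and $W:=e^{T(P-\lambda_1I_n)}$. For $\xi\in\mathbb R^n$ with $|\xi|\leq r_0$, the state $\xi e_1$ has a null control of total variation at most $1$. Used during any one period, this control adds $-W\xi e_1$ to the state at the end of that period. The coefficients $z_l:=\int_\Omega y(lT)e_1\,dx\in\mathbb R^n$ can thus be made to satisfy
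\[
z_{l+1}=W(z_l-\xi_l),\qquad|\xi_l|\leq r_0,
\]
where the $\xi_l$ are at our disposal.

As in \cite[Proposition 2.6]{WYY}, the convex set of all finite sums $\sum_lW^{-l}\xi_l$ with $|\xi_l|\leq r_0$ is the whole of $\mathbb R^n$. Indeed, otherwise some linear form $\phi\neq0$ would be bounded above on it, so that $\sum_l|(W^\top)^{-l}\phi|<+\infty$. This is impossible, because by \eqref{spec} all the eigenvalues of $W^{-1}$ have modulus at least $1$. So we can achieve $z_l=0$ for some $l$.

We then switch the control off. Since $\lambda_2>\lambda_1$, \eqref{spec} implies that the state decays exponentially. Once $\|y(kT)\|\leq r_0$, one more period brings the state exactly to zero within the constraint. This proves (i).

\vskip 5pt
\emph{Step 3. We prove (ii).}

Sufficiency follows from (i) and Theorem~\ref{thm1}. Conversely, suppose that the system is constrained null controllable. Then \eqref{spec} holds by Step 1. Moreover, some nonzero state is brought to zero at a time $kT$. By Corollary~\ref{none} on $[0,kT]$, the set $(E+T\mathbb N)\cap(0,kT]$ contains an increasing sequence with a finite sum in \eqref{brj}. A tail of this sequence lies in a single period. Hence $\Br(E)<+\infty$.\qed

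\begin{remark}\label{rem}
In \cite{WYY} there are finitely many impulses $\chi_{\omega_k}Q_ku_j$ in each period, with $\|u_j\|\leq1$. The authors ask whether their rank condition and \eqref{spec} suffice for constrained approximate null controllability when the regions $\omega_k$ are proper subsets of $\Omega$. They do, even if the $\omega_k$ have no common point. Put $m_k:=\int_{\omega_k}e_1^2\,dx>0$ and $m_0:=\min_km_k$. The impulse $u_j=(m_0/m_k)\xi_je_1$ with $|\xi_j|\leq1$ is admissible, and it changes the coefficient of $e_1$ by $m_0Q_k\xi_j$. By \cite[Proposition 2.6]{WYY}, finitely many such impulses make this coefficient zero. The state then decays exponentially, as in Step 2.
\end{remark}

\section{Appendix}

\begin{proof}[Proof of \eqref{cvx}]
This is the logarithmic convexity argument of Agmon and Nirenberg \cite{AN}. On an interval of times $>s$ where $f\neq0$, put $\Theta:=\|\nabla f\|^2/\|f\|^2$ and $\varrho:=\triangle f+\Theta f$. Since $\langle\varrho,f\rangle=0$,
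\[
\frac12\Theta'=-\frac{\langle\varrho,\partial_tf\rangle}{\|f\|^2}=-\frac{\|\varrho\|^2+\langle\varrho,af\rangle}{\|f\|^2}\leq\frac{\|a\|_\infty^2}4,\qquad\big|(\log\|f\|)'+\Theta\big|\leq\|a\|_\infty.
\]
So $\Theta$ remains bounded as time increases, and $f$ does not vanish if $f(s)\neq0$. Moreover, $\log\|f\|$ differs from a convex function by at most $\|a\|_\infty(T+4)+\|a\|_\infty^2(T+4)^2/4$. This gives \eqref{cvx}.
\end{proof}

\begin{proof}[Proof of \eqref{gau}]
Let $d(x):=\operatorname{dist}(x,\omega)$, $d_0:=\inf_{\omega'}d>0$, $\lambda>0$ and $f:=U(\cdot,s)\chi_\omega v$. Since $a\leq0$ and $|\nabla d|\leq1$, an integration by parts gives
\[
\frac{d}{dt}\|e^{\lambda d}f\|^2\leq2\lambda^2\|e^{\lambda d}f\|^2.
\]
Hence $\|\chi_{\omega'}f(t)\|\leq e^{\lambda^2(t-s)-\lambda d_0}\|v\|$. The choice $\lambda=d_0/(2(t-s))$ gives \eqref{gau} with $c_*=d_0^2/4$.
\end{proof}

\begin{thebibliography}{99}

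\bibitem{AN} S. Agmon and L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, Comm. Pure Appl. Math., 20 (1967), 207--229.

\bibitem{ABDG} F. Ammar-Khodja, A. Benabdallah, C. Dupaix and M. Gonz\'alez-Burgos, A Kalman rank condition for the localized distributed controllability of a class of linear parabolic systems, J. Evol. Equ., 9 (2009), 267--291.

\bibitem{BM} N. Burq and I. Moyano, Propagation of smallness and control for heat equations, J. Eur. Math. Soc., 25 (2023), 1349--1377.

\bibitem{CL} X. Chen and K. Le Balc'h, Observability from measurable sets for strongly coupled parabolic systems, arXiv:2610.31876.

\bibitem{FZ} E. Fern\'andez-Cara and E. Zuazua, The cost of approximate controllability for heat equations: the linear case, Adv. Differential Equations, 5 (2000), 465--514.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, Controllability of Evolution Equations, Lecture Notes Series 34, Seoul National University, 1996.

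\bibitem{LR} G. Lebeau and L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, Comm. Partial Differential Equations, 20 (1995), 335--356.

\bibitem{LZ} P. Lissy and E. Zuazua, Internal observability for coupled systems of linear partial differential equations, SIAM J. Control Optim., 57 (2019), 832--853.

\bibitem{M} L. Miller, Geometric bounds on the growth rate of null-controllability cost for the heat equation in small time, J. Differential Equations, 204 (2004), 202--226.

\bibitem{P} K. D. Phung, Carleman commutator approach in logarithmic convexity for parabolic equations, Math. Control Relat. Fields, 8 (2018), 899--933.

\bibitem{PW} K. D. Phung and G. Wang, An observability estimate for parabolic equations from a measurable set in time and its applications, J. Eur. Math. Soc., 15 (2013), 681--703.

\bibitem{PWX} K. D. Phung, G. Wang and Y. Xu, Impulse output rapid stabilization for heat equations, J. Differential Equations, 263 (2017), 5012--5041.

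\bibitem{PWZ} K. D. Phung, L. Wang and C. Zhang, Bang-bang property for time optimal control of semilinear heat equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 31 (2014), 477--499.

\bibitem{QW} S. Qin and G. Wang, Controllability of impulse controlled systems of heat equations coupled by constant matrices, J. Differential Equations, 263 (2017), 6456--6493.

\bibitem{W} G. Wang, $L^\infty$-null controllability for the heat equation and its consequences for the time optimal control problem, SIAM J. Control Optim., 47 (2008), 1701--1720.

\bibitem{WYY} L. Wang, Q. Yan and H. Yu, Constrained approximate null controllability of coupled heat equation with periodic impulse controls, arXiv preprint, May 2020.

\bibitem{Y} J.-C. Yoccoz, Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques, Ast\'erisque, 231 (1995), 3--88.

\end{thebibliography}

\end{document}
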